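\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\p}{\mathfrak p}
\newcommand{\Np}{\mathrm N\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}

\title{Subexponential bounds for the $abc$ problem\\
and for $S$-integral points on elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that all coprime positive integers with $a+b=c$ satisfy
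$\log c\le\exp(C\sqrt{\log R\,\log\log R})$, where $R=\rad(abc)>2$ and $C$ is
absolute. The best previous bound was $\log c\le\exp(C\log R/\log\log R)$.
Over every number field we prove effective subexponential bounds for the $abc$
problem and for $S$-integral points on an elliptic curve, uniformly in the
degree and the discriminant. These bounds are unconditional, and they are
stronger than those which Bosser and Surroca deduced from the Birch and
Swinnerton-Dyer conjecture. The main tool is a gap inequality of Thue--Siegel
type in many variables.
\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $d$, and let $D_K$ be the absolute value of
its discriminant. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real
or $p$-adic absolute value, and let $d_v$ be the local degree. Put
$h_K(\xi)=\sum_v d_v\log\max(1,|\xi|_v)$ and $h=h_K/d$, and similarly for
projective points. Write $\log^*x=\max(1,\log x)$. For a finite set $S$ of
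prime ideals put $\Sigma_S=\sum_{\p\in S}\log\Np$. For $a,b,c\in K^\times$, the
logarithmic radical $\rad_K(a:b:c)$ is $\Sigma_S$, where $S$ is the set of
primes at which the orders of $a,b,c$ are not all equal. For coprime positive
integers with $a+b=c$ we write $R=\prod_{p\mid abc}p$.

\subsection{Previous results}

Assuming the Hasse--Weil conjecture and the Birch and Swinnerton-Dyer
conjecture, Bosser and Surroca \cite[Theorems 3.4 and 4.2]{BS} proved that the
$S$-integral points $P\in E(K)$ of a fixed elliptic curve satisfy
\begin{equation}\label{BS1}
h(x(P))\le\exp\bigl\{\alpha_1^d+\alpha_2d^6(\log^*D_K)^2
[\Sigma_S+\log(d\log^*D_K)]\bigr\},
\end{equation}
and that the solutions of $a+b=c$ in $K^\times$ satisfy
\begin{equation}\label{BS2}
h_K(a:b:c)<\exp\{\beta_1\rad_K(a:b:c)^3+\beta_2\}.
\end{equation}
The best unconditional results known to us are the following. (We leave aside
claims that rest on inter-universal Teichm\"uller theory.)

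\emph{The $abc$ problem over $\Q$.} Stewart and Yu \cite{SY} proved
$\log c\ll R^{1/3}(\log R)^3$. Pasten \cite{P2} proved
\begin{equation}\label{Pas}
\log c\le q\exp\bigl(C\sqrt{\log R\,\log\log R}\bigr),
\end{equation}
where $q$ is the least of the greatest prime factors of $a$, $b$ and $c$. He
also showed that $q$ can be replaced by $1/\eta$ if $a\le c^{1-\eta}$. In
general one only knows $q\le R^{1/3}$. Recently Zhang proposed a proof of
$\log\log c=o(\log R)$, as reported in \cite{New}. The preprint \cite{New}
obtains the best general bound so far,
\begin{equation}\label{record}
\log\log c\ll\frac{\log R}{\log\log R}.
\end{equation}

\emph{The $abc$ problem over number fields.} For fixed $K$, Gy\H ory \cite{Gy}
proved a bound of the form $h_K(a:b:c)\le\exp\{(\frac13+o(1))\rad_K(a:b:c)\}$.
Scoones \cite{Sc} independently obtained the exponent $1/3$ with the radical
taken in the Hilbert class field.

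\emph{Elliptic curves.} Baker's method gives bounds for $h(x(P))$ that contain
a fixed positive power of $\max_{\p\in S}\Np$; see \cite{Bu,HH,BEG}.

\subsection{New results}

\begin{thm}\label{thmQ}
There is an absolute constant $C$ such that all coprime positive integers with
$a+b=c$ satisfy
\[
\log c\le\exp\bigl(C\sqrt{\log R\,\log^*\log R}\bigr).
\]
\end{thm}

This lowers the exponent of $\log R$ in \eqref{record} from $1-o(1)$ to
$\frac12+o(1)$, and it removes the factor $q$ from \eqref{Pas}.

To state the results over number fields, put
\[
\Sigma=\Sigma_S+\log D_K+16d,\qquad \sigma=\Sigma/d\ge16,\qquad
\Psi=\sqrt{d\,\Sigma\log\sigma},\qquad
\Pi(S)=\prod_{\p\in S}(e\log^*\Np).
\]

\begin{thm}\label{main}
There is an effectively computable absolute constant $C$ with the following
property. Let $\xi$ and $1-\xi$ be $S$-units of $K$. Let $S_1\subset S$, and
let $B\ge1$ satisfy $B\ge\sum_{\p\in S\setminus S_1}|\ord_\p\xi|\log\Np$. Then
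\[
h_K(\xi)\le B\,D_K^{1/2}\,\Pi(S_1)\,e^{C\Psi}.
\]
In particular $h_K(\xi)\le D_K^{1/2}\,\Pi(S)\,e^{C\Psi}$.
\end{thm}

The next two corollaries replace \eqref{BS2} and \eqref{BS1}. They assume no
conjecture, and all their constants are effective.

\begin{cor}\label{corabc}
Let $a+b=c$ in $K^\times$, and let $S$ be the set defining $\rad_K(a:b:c)$.
Then, with absolute constants $C$ and $C'$,
\[
h_K(a:b:c)\le D_K^{1/2}\,\Pi(S)\,e^{C\Psi}
\le D_K^{1/2}\exp\Bigl(C'\,\Sigma\,\frac{\log\log\sigma}{\log\sigma}\Bigr).
\]
In particular, for every $\delta>0$,
\[
h_K(a:b:c)\le C(\delta)^d\,D_K^{1/2+\delta}\exp\{\delta\rad_K(a:b:c)\}.
\]
\end{cor}

\begin{cor}\label{corE}
Let $E:y^2=x^3+a_4x+a_6$ be an elliptic curve, with $a_4,a_6$ integers of a
number field $K_0$. Let $K/K_0$ be a finite extension and $S$ a finite set of
primes of $K$. If $P\in E(K)\setminus\{O\}$ and $x(P)$ is an $S$-integer, then
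\[
h(x(P))\le D_K^{12}\,\Pi(S)^{24}\,e^{C(E)\Psi}.
\]
In particular $h(x(P))\le C(E,\delta)^d\,D_K^{12+\delta}\,e^{\delta\Sigma_S}$
for every $\delta>0$.
\end{cor}

For fixed $K$ and $|S|\le\sqrt{\Sigma/\log\Sigma}$, both corollaries give the
bound $\exp O(\sqrt{\Sigma\log\Sigma})$. We obtain a bound of this strength for
arbitrary $S$ only in Theorem~\ref{thmQ}. There we combine Theorem~\ref{main}
with a theorem of Pasten on $abc$ triples over $\Q$.

\subsection{The method}

Theorem~\ref{main} rests on the following inequality. For
$\xi\in K\setminus\{0,1\}$, let $T$ be the set consisting of the finite places
with $|1-\xi|_v<1$ and the infinite places with $|1-\xi|_v\le1/2$. Put
\[
H=h_K(\xi),\qquad H'=-\sum_{v\in T}d_v\log|1-\xi|_v .
\]
Both numbers are within $d\log2$ of $h_K(1-\xi)$, so
\begin{equation}\label{HH}
|H-H'|\le2d .
\end{equation}
For $v\in T$ we have $|\xi|_v=1$ if $v$ is finite, and
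$1/2\le|\xi|_v\le3/2$ if $v$ is infinite.

\begin{thm}[Gap inequality]\label{gap}
Let $\xi\in K\setminus\{0,1\}$ and $n\ge2$. Let $\eps>0$ and
$\theta_1,\dots,\theta_n\in[0,1/2]$ be rational numbers with
$|\theta_i-\theta_j|\ge2\eps$ for $i\ne j$. Let $r_1,\dots,r_n\in K^\times$.
Let $A_v$ be positive real numbers, almost all equal to $1$, such that for all
$i,j$
\begin{align}
|r_i|_v\,|\xi|_v^{\theta_i}&\le A_v&&\text{for all }v,\label{hyp1}\\
|r_i-r_j|_v&\le A_v\,|1-\xi|_v^{\eps}&&\text{for }v\in T.\label{hyp2}
\end{align}
Then, with an effective absolute constant $C_1$,
\[
\sum_vd_v\log A_v\ge\Bigl(1-\frac4n\Bigr)\eps H-C_1\,d\,n\log n .
\]
\end{thm}

The last term does not depend on $\eps$ or on the $\theta_i$. Here is how this
is used when $K=\Q$. Choose $\eps$ so that $\eps H$ has the size of $\log R$.
If $H$ is very large, there are very many admissible values of $\theta$. The box
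principle then gives a solution of \eqref{hyp1} and \eqref{hyp2} with
$\sum_v\log A_v\approx\eps H-\Delta$, where the saving $\Delta$ is large. The
gap inequality forces $\Delta\ll(\log R)/n+n\log n$. The best choice of $n$
makes the right side $O(\sqrt{\log R\log\log R})$.

Several ideas come from earlier work. The effective use of the Thue--Siegel
principle for roots of high order is due to Bombieri \cite{Bo} and, in the
$p$-adic case, to Bombieri and Cohen \cite{BC}. Interpolation determinants are
due to Laurent \cite{La}. Semistability of tensor products was applied to
Diophantine approximation by Faltings and W\"ustholz \cite{FW}. The separation
of primes by the size of their exponents, in the proof of Theorem~\ref{thmQ},
is Pasten's \cite{P2}. We use nothing from \cite{New} or from Zhang's work, and
the proof of Theorem~\ref{main} does not use linear forms in logarithms.

Sections \ref{secstab}--\ref{secgap} prove Theorem~\ref{gap}.
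Section~\ref{secbox} proves Theorem~\ref{main}, and Section~\ref{secapp} gives
the applications.

\section{An interpolation lemma}\label{secstab}

In Sections \ref{secstab}--\ref{secgap} the data of Theorem~\ref{gap} are fixed,
and
\[
\eta=\eps/n .
\]
Note that $\eps\le1/4$. In this section we fix an embedding $K\subset\C$.

\subsection{A semistable bundle}

Let $V=\C^n$, with standard basis $e_1,\dots,e_n$. Define two more bases by
\[
b_1=\sum_{i=1}^ne_i,\quad b_i=e_i\ \ (i\ge2);\qquad\qquad
b_1'=\sum_{i=1}^nr_ie_i,\quad b_i'=r_ie_i\ \ (i\ge2).
\]
To each $x\in\PP^1(\C)$ attach a basis of $V$ with weights, as follows.
\[
\begin{array}{c|c|c}
x&\text{basis}&\text{weights}\\\hline
0&(e_i)&\theta_1,\dots,\theta_n\\
\infty&(e_i)&-\theta_1,\dots,-\theta_n\\
1&(b_i)&\eps,0,\dots,0\\
\xi&(b_i')&\eta,0,\dots,0\\
\text{any other point}&(e_i)&0,\dots,0
\end{array}
\]
Let $U$ be an exterior or symmetric power of $V$. At each $x$ it has the induced
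monomial basis $(u_j)$, where the weight of a monomial is the sum of the weights
of its factors. For nonzero $s=\sum s_ju_j\in U\otimes\C(t)$ put
\[
\nu_x(s)=\min_j\,(\ord_xs_j+\wt u_j),\qquad \deg s=\sum_x\nu_x(s).
\]
Multiplying $s$ by an element of $\C(t)^\times$ does not change $\deg s$.

We use two standard facts on vector bundles over a smooth complex projective
curve \cite[\S6.4]{Laz}. A bundle that is not semistable has a unique maximal
destabilizing subbundle. Every symmetric power of a semistable bundle is
semistable \cite[Corollary 6.4.14]{Laz}.

\begin{lemma}\label{stable}
For $m\ge1$, every nonzero $s\in\Sym^mV\otimes\C(t)$ satisfies
$\deg s\le m(\eps+\eta)/n$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $W\subset V\otimes\C(t)$ be a subspace of dimension $q$, with
$0<q<n$, and let $w=\sum_Iw_Ie_I$ generate $\bigwedge^qW$. We show that
$\deg w\le0$.

Suppose first that $W$ is a coordinate subspace, so that we may take $w=e_I$.
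Then $\nu_0(w)+\nu_\infty(w)=0$. All coordinates of $b_1$ and of $b_1'$ are
nonzero, so neither vector lies in $W$. Hence $\nu_1(w)=\nu_\xi(w)=0$, and
$\deg w=0$.

Otherwise, scale $w$ so that the $w_I$ are coprime polynomials. Then
$\nu_1(w)\le\eps$, $\nu_\xi(w)\le\eta$, and $\nu_x(w)=0$ for
$x\notin\{0,1,\xi,\infty\}$. Choose $I$ with $w_I\neq0$, and write $W$ as the
row space of a matrix that has the identity in the columns $I$. This matrix has
a nonzero entry outside those columns. So $w_J\ne0$ for some
$J=(I\setminus\{i\})\cup\{j\}$ with $i\in I$ and $j\notin I$. Let $t^k$ occur in
$w_I$ and $t^{k'}$ in $w_J$, and put
$\alpha=k+\sum_{l\in I}\theta_l$ and $\alpha'=k'+\sum_{l\in J}\theta_l$. Then
\[
\nu_0(w)+\nu_\infty(w)\le\min(\alpha,\alpha')-\max(\alpha,\alpha')
=-|k-k'+\theta_i-\theta_j|\le-2\eps,
\]
because $2\eps\le|\theta_i-\theta_j|\le1/2$. Thus $\deg w\le\eta-\eps\le0$.

\emph{Step 2.} Let $l$ be a common denominator of all the weights. Let
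$Y\to\PP^1$ be the smooth projective curve with function field
$\C(t^{1/l},(t-1)^{1/l},(t-\xi)^{1/l})$. This is a Galois cover, say of degree
$g$. Its ramification indices over $0,1,\xi,\infty$ are divisible by $l$.
Define a vector bundle $\mathcal V$ on $Y$ with generic fibre $V\otimes\C(Y)$ as
follows. At a point over $x$, with uniformizer $z$ and ramification index
$\rho$, a local basis is $(z^{-\rho\wt u_j}u_j)_j$, where $(u_j)$ is the basis of
$V$ attached to $x$. Then $\deg\mathcal V=g(\eps+\eta)>0$. A nonzero vector $s$
defined over $\C(t)$ generates a saturated line subbundle of
$\bigwedge^q\mathcal V$, or of $\Sym^m\mathcal V$, of degree $g\deg s$.

Suppose that $\mathcal V$ is not semistable. The Galois group preserves
$\mathcal V$, and so it preserves the maximal destabilizing subbundle. By Galois
descent, the generic fibre of this subbundle comes from a proper nonzero
subspace of $V\otimes\C(t)$. By Step~1 the subbundle has degree at most $0$,
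which is a contradiction. So $\mathcal V$ is semistable. Hence
$\Sym^m\mathcal V$ is semistable, of slope $gm(\eps+\eta)/n$, and the lemma
follows.
\end{proof}

\subsection{The matrix}

Let $m$ be a positive integer. Put
\[
\Lambda=\{\lambda\in\Z_{\ge0}^n:\lambda_1+\dots+\lambda_n=m\},\qquad
L=|\Lambda|,\qquad N=\lceil m(\eps+\eta)/n\rceil,\qquad
k_\lambda=\lfloor\theta\cdot\lambda\rfloor,
\]
\[
\mathcal C=\{(\lambda,k)\in\Lambda\times\Z:\ k_\lambda\le k<k_\lambda+N\}.
\]
For $\mu\in\Lambda$ and $j\ge0$ define
\[
c_\mu(\lambda)=\prod_{i=2}^n\binom{\lambda_i}{\mu_i},\qquad
\varphi_{\mu,j}(\lambda,k)=c_\mu(\lambda)\binom kj .
\]
In multi-index notation, the multinomial theorem gives the following identities
in $\Sym^mV$:
\begin{equation}\label{multi}
\frac{b^\mu}{\mu!}=\sum_{\lambda\in\Lambda}c_\mu(\lambda)\frac{e^\lambda}{\lambda!},
\qquad
\frac{b'^{\,\mu}}{\mu!}=\sum_{\lambda\in\Lambda}c_\mu(\lambda)\,r^\lambda
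\frac{e^\lambda}{\lambda!}.
\end{equation}
For $\alpha\in\{\eps,\eta\}$ put
$I_\alpha=\{(\mu,j)\in\Lambda\times\Z:0\le j<\lfloor\alpha\mu_1\rfloor\}$.
Let $X=(X_1,\dots,X_n)$. Let $\mathcal M(X,t)$ be the matrix with columns
indexed by $(\lambda,k)\in\mathcal C$ and with two families of rows:
\[
\bigl(\varphi_{\mu,j}(\lambda,k)\bigr)\quad\text{for }(\mu,j)\in I_\eps,
\qquad\qquad
\bigl(\varphi_{\mu,j}(\lambda,k)X^\lambda t^k\bigr)\quad\text{for }(\mu,j)\in I_\eta .
\]

\begin{lemma}\label{rank}
The rows of $\mathcal M(r,\xi)$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose there is a nontrivial relation, with coefficients $x_{\mu,j}$ on the
first family and $y_{\mu,j}$ on the second. Define
\[
\omega=\sum_{I_\eps}\frac{x_{\mu,j}}{(t-1)^{j+1}}\frac{b^\mu}{\mu!}
+\sum_{I_\eta}\frac{y_{\mu,j}\,\xi^j}{(t-\xi)^{j+1}}\frac{b'^{\,\mu}}{\mu!}
=\sum_{\lambda}\omega_\lambda(t)\frac{e^\lambda}{\lambda!}.
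\]
By \eqref{multi}, the relation says that the residues of
$t^k\omega_\lambda\,dt$ at $1$ and $\xi$ add up to zero for every
$(\lambda,k)\in\mathcal C$.

Let $\psi_\lambda$ be the sum of the principal parts of
$t^{k_\lambda}\omega_\lambda$ at $1$ and $\xi$. It is regular elsewhere and
vanishes at $\infty$. For $0\le l<N$, the residues of $t^l\psi_\lambda\,dt$ at
the finite points add up to zero. So the coefficients of $t^{-1},\dots,t^{-N}$
in the expansion of $\psi_\lambda$ at $\infty$ vanish, that is,
$\ord_\infty\psi_\lambda\ge N+1$. Put
\[
s=\sum_\lambda t^{-k_\lambda}\psi_\lambda\,\frac{e^\lambda}{\lambda!}.
\]
Then $s-\omega$ is regular at $1$ and $\xi$. Since $\omega$ has a pole at one of
these points, $s\ne0$. The coefficient of $b^\mu$ in $s$ has a pole of order at
most $\lfloor\eps\mu_1\rfloor$ at $1$, so $\nu_1(s)\ge0$. In the same way
$\nu_\xi(s)\ge0$. Moreover
\[
\nu_0(s)\ge\min_\lambda(\theta\cdot\lambda-k_\lambda)\ge0,\qquad
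\nu_\infty(s)\ge\min_\lambda(N+1+k_\lambda-\theta\cdot\lambda)>N,
\]
and $\nu_x(s)\ge0$ at every other point. Thus $\deg s>N$, contrary to
Lemma~\ref{stable}.
\end{proof}

\section{The auxiliary polynomial}\label{secdet}

We now let $m\to\infty$ with all other data fixed, and we put
\[
Q=\frac{\eta Lm^2}{n(n+1)} .
\]
The symbols $\sim$ and $o(\cdot)$ refer to this limit. In this section and the
next, an estimate $O(\cdot)$ holds with an \emph{absolute} constant as soon as
$m$ is large enough in terms of the data.

\begin{prop}\label{aux}
For every large $m$ there is a polynomial $G\in\Z[X,t]$ with $G(r,\xi)\ne0$ and
with the following properties.
\begin{enumerate}
\item[(a)] $G$ is homogeneous in $X$ of degree $D\sim Q$, and $\deg_tG=O(nQ)$.
\item[(b)] There are real numbers $w=O(nQ)$ and $W\sim(\eps+\eta)(1+1/n)Q$ such
that every monomial $X^\nu t^l$ of $G$ satisfies $w\le l-\theta\cdot\nu\le w+W$.
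\item[(c)] There is a real number $\Omega\sim(2\eps-\eta)Q$ such that every
monomial $U^\nu Z^l$ of $G(1,1+U_2,\dots,1+U_n,1+Z)$ satisfies
$\eps|\nu|+l\ge\Omega$.
\item[(d)] The sum $\|G\|_1$ of the absolute values of the coefficients of $G$
satisfies $\log\|G\|_1=O(Q\,n\log n)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Counting.} By symmetry, $\sum_{\mu\in\Lambda}\mu_1=Lm/n$. The points
$\mu/m$ become equidistributed in the simplex
$\{x\in\R_{\ge0}^n:\sum x_i=1\}$. On this simplex $x_1^2$ has mean $2/(n(n+1))$
and $x_1x_2$ has mean $1/(n(n+1))$. It follows that
\begin{equation}\label{sums}
\begin{gathered}
m|I_\eta|\sim(n+1)Q,\qquad
\sum_{I_\eta}\mu_1\sim2Q,\qquad
J:=\sum_{I_\eta}\mu_2\sim Q,\qquad
\sum_{I_\eta}(j+1)\sim\eta Q,\\
m|I_\eps|\sim n(n+1)Q,\qquad \sum_{I_\eps}\mu_1\sim2nQ .
\end{gathered}
\end{equation}
Also $\sum_{I_\eta}\mu_i=J$ for every $i\ge2$.

\emph{Definition of $G$.} By Lemma~\ref{rank} there is a set of columns
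$\mathcal C'\subset\mathcal C$, of size $|I_\eps|+|I_\eta|$, such that the
corresponding minor $F(X,t)\in\Z[X,t]$ of $\mathcal M$ satisfies
$F(r,\xi)\ne0$. We have
$|\mathcal C'|\ge\sum_\mu((\eps+\eta)\mu_1-2)\ge L(N-3)$, so
\begin{equation}\label{omitted}
|\mathcal C\setminus\mathcal C'|\le3L .
\end{equation}

For $i\ge2$, the row $(\mu,j)$ of the second family is divisible by
$X_i^{\mu_i}$, because $c_\mu(\lambda)=0$ unless $\lambda_i\ge\mu_i$. So $X_i^J$
divides $F$.

The same holds for $i=1$. Indeed, for fixed $j$ the condition
$(\mu,j)\in I_\eta$ has the form $\mu_2+\dots+\mu_n\le s_j$. The corresponding
$c_\mu$ form a basis of the polynomials of degree at most $s_j$ on the
hyperplane $\sum\lambda_i=m$. Interchanging $\lambda_1$ and $\lambda_2$ in the
$c_\mu$ gives another basis of this space. Passing to the new basis in the
second family multiplies $F$ by a nonzero rational number. The new row $(\mu,j)$
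is divisible by $X_1^{\mu_2}$, so $X_1^J$ divides $F$.

We may therefore define
\[
G=F/(X_1\cdots X_n)^J\in\Z[X,t],
\]
and $G(r,\xi)\neq0$.

\emph{Proof of (a) and (b).} Each monomial of $F$ is a product of $|I_\eta|$
monomials $X^\lambda t^k$ with $(\lambda,k)\in\mathcal C$. So $G$ is homogeneous
in $X$ of degree
\[
D=m|I_\eta|-nJ=\sum_{I_\eta}\mu_1-J\sim Q .
\]
For large $m$ we have $0\le k\le m/2+N\le m$ on $\mathcal C$. Hence
$\deg_tG\le m|I_\eta|=O(nQ)$. We also have $-1\le k-\theta\cdot\lambda\le N-1$
on $\mathcal C$. By \eqref{sums}, this gives (b) with
\[
w=-|I_\eta|+J\sum_i\theta_i,\qquad W=N|I_\eta| .
\]

\emph{Proof of (c).} Substitute $X_1=1$, $X_i=1+U_i$ for $i\ge2$, and $t=1+Z$.
Give each $U_i$ the weight $\eps$ and $Z$ the weight $1$. We use the identity
\[
\binom kj(1+Z)^k=(1+Z)^j\sum_{j'\ge j}\binom{j'}j\binom k{j'}Z^{j'-j}
\]
and the same identity in each $U_i$. They show that the row $(\mu,j)$ of the
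second family is a linear combination, with coefficients in $\Z[U,Z]$, of the
vectors
\[
Z^{j'-j}\prod_{i\ge2}U_i^{\mu_i'-\mu_i}\cdot\varphi_{\mu',j'}
\qquad(\mu'\in\Lambda,\quad \mu_i'\ge\mu_i\text{ for }i\ge2,\quad j'\ge j).
\]
The terms with $(\mu',j')\in I_\eps$ are multiples of rows of the first family.
We delete them, which does not change the determinant. In each remaining term
$j'\ge\lfloor\eps\mu_1'\rfloor$, so the monomial in front has weight
\[
\eps(\mu_1-\mu_1')+j'-j\ge\eps\mu_1-j-1 .
\]
Hence, after the substitution, every monomial of $F$ has weight at least
\[
\Omega:=\sum_{I_\eta}(\eps\mu_1-j-1)\sim(2\eps-\eta)Q .
\]
The same holds for $G$, because each $1+U_i$ is a unit of $\Z[[U,Z]]$.

\emph{Proof of (d).} By (a), the number of monomials of $G$ is $e^{o(Q)}$. Each
coefficient is bounded by the maximum of $|G|=|F|$ on the torus
$|X_1|=\dots=|X_n|=|t|=1$. So we fix a point of this torus and bound $|F|$ there.

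Put $\gamma_\lambda=(m!/\lambda!)^{1/2}$, so that
$1\le\gamma_\lambda\le n^{m/2}$. Give $\Sym^m\R^n$ the inner product
\[
\langle x_1\cdots x_m,\,y_1\cdots y_m\rangle
=m!\sum_{\pi\in\mathfrak S_m}\prod_{i}\langle x_i,y_{\pi(i)}\rangle .
\]
For every orthonormal basis $(u_i)$ of $\R^n$, the vectors $u^\lambda/\lambda!$
are orthogonal, with norms $\gamma_\lambda$. For an integer $a$, let $\Gamma_a$
be the Gram matrix of the vectors $b^\mu/\mu!$ with $\mu_1\ge a$. By
\eqref{multi}, its entries are
$\sum_\lambda\gamma_\lambda^2c_\mu(\lambda)c_{\mu'}(\lambda)$. We claim that
\begin{equation}\label{gram}
(\det\Gamma_a)^{1/2}\le\prod_{\mu_1\ge a}n^{\mu_1/2}\gamma_\mu .
\end{equation}
To see this, choose an orthonormal basis with $u_1=b_1/\sqrt n$. Let $g$ be the
matrix that expresses $b_2,\dots,b_n$ in terms of $u_2,\dots,u_n$ modulo $u_1$.
Since $\det(b_1,\dots,b_n)=1$, we have $|\det g|=n^{-1/2}\le1$. The families
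$(b^\mu/\mu!)_{\mu_1\ge a}$ and $(u^\mu/\mu!)_{\mu_1\ge a}$ span the same space.
The transition matrix is block triangular with respect to $\mu_1$. Its diagonal
blocks are matrices of $n^{\mu_1/2}\Sym^{m-\mu_1}g$. The determinant of a
symmetric power of $g$ is a nonnegative power of $\det g$, and \eqref{gram}
follows.

Now multiply the column $(\lambda,k)$ of our minor by $\gamma_\lambda$. Group the
rows into blocks according to their family and the value of $j$. The rows of one
block are indexed by the $\mu$ with $\mu_1\ge a$, for some $a$. For
$0\le k\le m$ we have
\[
\binom kj\le n^j(1+1/n)^k\le\beta_j:=n^je^{m/n}.
\]
Since $|X^\lambda t^k|=1$, the Hermitian Gram matrix of the block is
\[
\Bigl(\sum_{(\lambda,k)\in\mathcal C'}\binom kj^2
\gamma_\lambda^2\,c_\mu(\lambda)c_{\mu'}(\lambda)\Bigr)_{\mu,\mu'} .
\]
As a positive semidefinite form it is at most $N\beta_j^2\,\Gamma_a$. The
absolute value of a determinant is at most the product of the volumes spanned by
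its blocks of rows. So \eqref{gram} gives
\begin{equation}\label{size}
\log|F|\le\sum_{\text{rows}}\log\gamma_\mu-\sum_{\mathcal C'}\log\gamma_\lambda
+\sum_{\text{rows}}\Bigl(\bigl(\tfrac12\mu_1+j\bigr)\log n+\frac mn
+\tfrac12\log N\Bigr),
\end{equation}
where the sums over rows run over both $I_\eps$ and $I_\eta$.

The first two sums cancel to the accuracy we need. Since $\gamma_\mu$ is
symmetric in the coordinates of $\mu$,
\[
\sum_{\text{rows}}\log\gamma_\mu
\le(\eps+\eta)\sum_{\mu\in\Lambda}\mu_1\log\gamma_\mu
=(\eps+\eta)\frac mn\sum_{\mu\in\Lambda}\log\gamma_\mu
\le\sum_{\mathcal C}\log\gamma_\lambda .
\]
By \eqref{omitted}, the difference of the first two sums in \eqref{size} is
therefore at most $\frac32Lm\log n=o(Q)$.

In the last sum of \eqref{size} we have $j\le\mu_1/2$. By \eqref{sums}, this sum
is at most
\[
\bigl(2(n+1)\log n+(n+1)^2/n+o(1)\bigr)Q=O(Q\,n\log n).
\]
This proves (d).
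\end{proof}

\section{Proof of Theorem \ref{gap}}\label{secgap}

We apply the product formula to $G(r,\xi)\in K^\times$. Below, $E_v$ denotes $0$
if $v$ is finite, and a quantity $O(Q\,n\log n)$ if $v$ is infinite.

Let $v\notin T$. For every monomial $X^\nu t^l$ of $G$, hypothesis \eqref{hyp1}
and Proposition~\ref{aux}(b) give
\[
|r^\nu\xi^l|_v
=\prod_i\bigl(|r_i|_v|\xi|_v^{\theta_i}\bigr)^{\nu_i}\cdot
|\xi|_v^{\,l-\theta\cdot\nu}
\le A_v^D\,|\xi|_v^w\max(1,|\xi|_v)^W .
\]
Using (d) at the infinite places, we get
\begin{equation}\label{outT}
\log|G(r,\xi)|_v\le D\log A_v+w\log|\xi|_v+W\log\max(1,|\xi|_v)+E_v .
\end{equation}

Let $v\in T$. By homogeneity,
\[
G(r,\xi)=\sum_{\nu,l}g_{\nu,l}\;r_1^{D-|\nu|}
\prod_{i\ge2}(r_i-r_1)^{\nu_i}\,(\xi-1)^l ,
\]
where the integers $g_{\nu,l}$ are the coefficients of the polynomial in (c).
They vanish unless $|\nu|\le D$ and $\eps|\nu|+l\ge\Omega$, and they satisfy
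$\sum|g_{\nu,l}|\le2^{D+\deg_tG}\|G\|_1$. By \eqref{hyp1}, we have
$|r_1|_v\le A_v$ if $v$ is finite and $|r_1|_v\le2A_v$ if $v$ is infinite. So
\eqref{hyp2} gives
\[
\log|G(r,\xi)|_v\le D\log A_v+\Omega\log|1-\xi|_v+E_v .
\]
For $v\in T$, the quantity $w\log|\xi|_v+W\log\max(1,|\xi|_v)$ is zero if $v$ is
finite and is $O(nQ)$ if $v$ is infinite. Thus \eqref{outT} also holds for
$v\in T$, with the additional term $\Omega\log|1-\xi|_v$ on the right.

Multiply by $d_v$ and sum over all $v$. The terms in $w$ cancel by the product
formula for $\xi$. We obtain
\[
0\le D\sum_vd_v\log A_v+WH-\Omega H'+O(d\,Q\,n\log n).
\]
Divide by $Q$, let $m\to\infty$, and use $\eta=\eps/n$ and \eqref{HH}. This gives
\[
\sum_vd_v\log A_v\ge
\Bigl(2-\frac1n-\Bigl(1+\frac1n\Bigr)^2\Bigr)\eps H-O(d\,n\log n).
\]
The coefficient of $\eps H$ is $1-3/n-1/n^2\ge1-4/n$. \qed

\section{Proof of Theorem \ref{main}}\label{secbox}

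We keep the notation $T,H,H'$. Write $\{x\}$ for the fractional part of $x$, and
put $u_\p=\ord_\p\xi$ and $f_\p=\ord_\p(1-\xi)$. A prime $\p\in T$ belongs to
$S$ and has $u_\p=0$ and $f_\p>0$.

\medskip
\noindent\emph{Step 1: parameters.} Put
$n=\lceil16\sqrt{\sigma/\log\sigma}\,\rceil\ge16$. Since
$\Psi=d\sqrt{\sigma\log\sigma}$, each of $\Sigma/n$, $dn\log n$ and $\log\Sigma$
is $O(\Psi)$, with effective absolute constants. Define
\[
\Delta=\frac{64\Sigma}n+2C_1dn\log n+5d,\qquad Y=4\Sigma+\Delta,\qquad
M=8\cdot7^d\,n\,e^{\Delta+2}\,B\,D_K^{1/2}\,\Pi(S_1).
\]
Then $\Delta=O(\Psi)$, and $2YM\le B\,D_K^{1/2}\,\Pi(S_1)\,e^{O(\Psi)}$. So it
suffices to prove $H<2YM$.

Suppose that $H\ge2YM$. Choose a rational number $\eps$ with
\[
Y\le\eps H\le2Y .
\]
Then $\eps\le1/M$. Let $\Theta_0$ be the set of integer multiples of $2\eps$ in
$[0,1/(2B)]$. It has at least $1/(4\eps B)$ elements.

\medskip
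\noindent\emph{Step 2: the numbers $A_v$.} We define a real number $a_\p\ge0$
for each prime. For $\p\in T$ put $a_\p=\{\eps f_\p\}$. For
$\p\notin S_1\cup T$ put $a_\p=|u_\p|/B$. In the second case
$0\le a_\p+\theta u_\p\le2|u_\p|/B$ for all $\theta\in\Theta_0$.

For $\p\in S_1\setminus T$, choose the $a_\p$ independently and uniformly in
$[0,1)$. Let $\Theta$ be the set of $\theta\in\Theta_0$ such that
$\{a_\p+\theta u_\p\}\le1/\log^*\Np$ for all $\p\in S_1\setminus T$. A given
$\theta$ lies in $\Theta$ with probability
$\prod_{\p\in S_1\setminus T}(\log^*\Np)^{-1}$. So we can fix the $a_\p$ in such
a way that
\begin{equation}\label{theta}
|\Theta|\ge\frac1{4\eps B\prod_{\p\in S_1}\log^*\Np}.
\end{equation}
By the hypothesis on $B$, every $\theta\in\Theta$ satisfies
\begin{equation}\label{loss}
\sum_{\p\notin T}\{a_\p+\theta u_\p\}\log\Np\le|S_1|+2 .
\end{equation}
Define $A_\p$ by $A_\p^{d_\p}=\Np^{\,a_\p}$; thus $A_\p=1$ for $\p\notin S$. At
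the infinite places choose the $A_v>0$ so that
\begin{equation}\label{total}
\sum_vd_v\log A_v=\eps H'-\Delta .
\end{equation}

\medskip
\noindent\emph{Step 3: many solutions of \eqref{hyp1}.} For $\theta\in\Theta$ let
\[
\mathcal B_\theta=\{r\in K:\ |r|_v\le A_v|\xi|_v^{-\theta}\text{ for all }v\}.
\]
The conditions at the finite places say that $r$ lies in the fractional ideal
$\mathfrak a=\prod_\p\p^{-\lfloor a_\p+\theta u_\p\rfloor}$.

A compact symmetric convex body $\mathcal K\subset\R^d$ contains at least
$\mathrm{vol}(\mathcal K)/(2^d\kappa)$ points of any lattice of covolume
$\kappa$. Indeed, by averaging, some translate of $\frac12\mathcal K$ contains
that many lattice points, and we subtract one of these from all of them. If $K$
has $s_1$ real and $s_2$ complex places, then $\mathfrak a$ has covolume
$2^{-s_2}D_K^{1/2}\,\mathrm N\mathfrak a$ in $\R^{s_1}\times\C^{s_2}$. The
conditions at the infinite places define a body of volume
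$2^{s_1}\pi^{s_2}\prod_{v\mid\infty}(A_v|\xi|_v^{-\theta})^{d_v}$. Using
$\pi/2\ge1$, the product formula and \eqref{total}, we get
\[
|\mathcal B_\theta|
\ge\frac{\prod_{v\mid\infty}(A_v|\xi|_v^{-\theta})^{d_v}}
{D_K^{1/2}\,\mathrm N\mathfrak a}
=D_K^{-1/2}\exp\Bigl(\eps H'-\Delta-\sum_\p\{a_\p+\theta u_\p\}\log\Np\Bigr).
\]
Put
\[
Z=\prod_{\p\in T}\Np^{\lfloor\eps f_\p\rfloor}
\prod_{v\in T,\ v\mid\infty}|1-\xi|_v^{-\eps d_v},
\qquad\text{so that}\qquad
\log Z=\eps H'-\sum_{\p\in T}a_\p\log\Np .
\]
By \eqref{loss},
\[
|\mathcal B_\theta|\ge Z_0:=Z\,D_K^{-1/2}\,e^{-\Delta-|S_1|-2}.
\]
We have $\log Z\ge4\Sigma+\Delta-2d-\Sigma_S$ and $|S_1|\le2\Sigma_S$. Hence
$Z_0\ge2$, and $\mathcal B_\theta$ has at least $Z_0/2$ nonzero elements.

\medskip
\noindent\emph{Step 4: the box principle.} For a prime $\p\in T$, let
$\mathcal U_\p$ be the valuation ring of $K_\p$. For an infinite place $v\in T$,
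let $\mathcal U_v=\{x\in K_v:|x|_v\le2A_v\}$. Every $\mathcal B_\theta$ maps
diagonally into $\mathcal U=\prod_{v\in T}\mathcal U_v$.

We partition each $\mathcal U_v$ into sets of diameter at most
$A_v|1-\xi|_v^\eps$. At a prime $\p$ we use the residue classes modulo
$\p^{\lfloor\eps f_\p\rfloor}$; they have the required diameter because
$a_\p=\{\eps f_\p\}$. At an infinite place we use intervals or a square grid,
and at most $(7|1-\xi|_v^{-\eps})^{d_v}$ sets are needed. This partitions
$\mathcal U$ into at most $7^dZ$ cells.

Two distinct elements $r,r'$ of the same $\mathcal B_\theta$ never lie in the
same cell. For suppose that they do. Put $\kappa_v=1$ at the finite places and
$\kappa_v=2$ at the infinite ones. Then
$|r-r'|_v\le\kappa_vA_v|\xi|_v^{-\theta}$ for $v\notin T$, and
$|r-r'|_v\le\kappa_vA_v|\xi|_v^{-\theta}|1-\xi|_v^\eps$ for $v\in T$. The product
formula and \eqref{total} give $0\le d\log2-\Delta$, which is false.

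So, for each $\theta\in\Theta$, the nonzero elements of $\mathcal B_\theta$
occupy at least $Z_0/2$ cells. By \eqref{theta},
\[
\frac{|\Theta|\,Z_0/2}{7^dZ}
\ge\frac1{8\cdot7^d\,\eps\,e^{\Delta+2}\,B\,D_K^{1/2}\,\Pi(S_1)}
=\frac n{\eps M}\ge n .
\]
Hence there are distinct $\theta_1,\dots,\theta_n\in\Theta$ and nonzero elements
$r_i\in\mathcal B_{\theta_i}$ that all lie in one cell.

\medskip
\noindent\emph{Step 5: conclusion.} These $\theta_i$ and $r_i$ satisfy all the
hypotheses of Theorem~\ref{gap}. With \eqref{total}, that theorem gives
\[
\eps H'-\Delta\ge(1-4/n)\,\eps H-C_1dn\log n .
\]
Using \eqref{HH}, $\eps H\le2Y$ and $n\ge16$, we find
\[
\Delta\le\frac{8Y}n+2d+C_1dn\log n
\le\frac\Delta2+\frac{32\Sigma}n+2d+C_1dn\log n=\Delta-\frac d2 .
\]
This contradiction proves Theorem~\ref{main}. \qed

\section{Applications}\label{secapp}

\subsection{Proof of Theorem \ref{thmQ}}

We use the following unconditional theorem of Pasten \cite[Theorem 16.8]{P1},
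which is restated in \cite[\S2.3]{P2}. \emph{For every $\delta>0$ there is a
number $\kappa_\delta$ such that all coprime positive integers with $a+b=c$
satisfy}
\begin{equation}\label{shimura}
\prod_{p\mid abc}\ord_p(abc)\le\kappa_\delta R^{8/3+\delta}.
\end{equation}

Apply Theorem~\ref{main} with $K=\Q$, $\xi=a/c$, and $S$ the set of primes
dividing $abc$. Then $h(\xi)=\log c$, $\Sigma=\log R+16$ and
$\Psi=\sqrt{\Sigma\log\Sigma}$. Put
\[
S_1=\{p\in S:\ord_p(abc)>e^\Psi\},\qquad B=\Sigma e^\Psi .
\]
This $B$ is admissible, and $\log B=O(\Psi)$. By \eqref{shimura} with
$\delta=1/3$, we have $|S_1|\Psi=O(\Sigma)$. Therefore
\[
\log\Pi(S_1)\le|S_1|\log(e\Sigma)
=O\Bigl(\frac{\Sigma\log\Sigma}\Psi\Bigr)=O(\Psi).
\]
Theorem~\ref{main} now gives $\log c\le e^{O(\Psi)}$. Since $R\ge2$, we have
$\Psi=O(\sqrt{\log R\,\log^*\log R})$. \qed

\subsection{Proof of Corollary \ref{corabc}}

\begin{lemma}\label{Pi}
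We have $\log\Pi(S)+\Psi\ll\Sigma\log\log\sigma/\log\sigma$, with an effective
absolute constant. Consequently, for every $\delta>0$,
\[
\log\Pi(S)+\Psi\le\delta\,(\Sigma_S+\log D_K)+O_\delta(d).
\]
\end{lemma}

\begin{proof}
Put $y=\sqrt\sigma\ge4$. There are at most $dy=\Sigma/\sqrt\sigma$ primes of
norm at most $y$, and each contributes at most $1+\log\log y$ to $\log\Pi(S)$.
The function $(1+\log u)/u$ decreases for $u\ge1$. So the other primes together
contribute at most $\Sigma_S(1+\log\log y)/\log y$. Also
$\Psi=\Sigma\sqrt{\log\sigma/\sigma}$. This proves the first assertion. The
resulting bound is at most $\delta\Sigma$ when $\sigma$ is large in terms of
$\delta$, and it is $O_\delta(d)$ otherwise.
\end{proof}

In Corollary~\ref{corabc}, both $\xi=a/c$ and $1-\xi=b/c$ are $S$-units, and
$h_K(a:b:c)\le h_K(\xi)+d\log2$. The corollary follows from Theorem~\ref{main},
with $S_1=S$ and $B=1$, and from Lemma~\ref{Pi}. \qed

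\subsection{Proof of Corollary \ref{corE}}

We use Siegel's classical reduction to unit equations. Implied constants now
depend on $E$. Write $x^3+a_4x+a_6=\prod_{i=1}^3(x-\alpha_i)$, and put
$\Delta_E=-16(4a_4^3+27a_6^2)$. Let $P=(x,y)$. If $y=0$ then $h(x)=O(1)$, so we
assume $y\ne0$. Choose $z_i$ with $z_i^2=x-\alpha_i$ and $z_1z_2z_3=y$. Put
\[
K'=K(\alpha_1,\alpha_2,\alpha_3),\qquad K''=K'(z_1,z_2).
\]
Then $z_3\in K''$ and $[K'':K]\le24$.

The extension $K''/K$ is unramified outside $\Delta_E$. This is clear for
$K'/K$. At a prime of $K'$ not dividing $\Delta_E$, either the three numbers
$x-\alpha_i$ have the same negative order, or at most one of them has nonzero
order. Their product is a square, so in both cases all three orders are even.
As the prime is odd, it is unramified in $K''$.

At a prime $\mathfrak P$ of $K''$ with ramification index $\rho\le24$ over $K$,
the exponent of the relative different is at most
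$\rho-1+\ord_{\mathfrak P}\rho$. So the relative different divides
$24!\,\Delta_E^{23}$, and
\[
\log D_{K''}\le24\log D_K+O(d).
\]

Let $S''$ be the set of primes of $K''$ that lie over $S$ or divide $\Delta_E$.
Then $\Sigma_{S''}\le24\Sigma_S+O(d)$. Since $e\log^*(q^f)\le(e\log^*q)^f$ and
$e\log^*q\le q^2$ for integers $q\ge2$ and $f\ge1$, we also have
$\Pi(S'')\le\Pi(S)^{24}e^{O(d)}$. The quantity $\Sigma$ attached to $(K'',S'')$
is $O(\Sigma)$, and $d\le[K'':\Q]\le24d$. So the quantity $\Psi$ attached to
$(K'',S'')$ is $O(\Psi)$.

The $z_i$ are $S''$-integers. For $i\neq j$, the product
$(z_i-z_j)(z_i+z_j)=\alpha_j-\alpha_i$ is an $S''$-unit, and hence so are both
factors. Put $u=z_1-z_3$. Then
\[
\xi_\pm=\frac{z_1\pm z_2}u\qquad\text{and}\qquad
1-\xi_\pm=-\frac{z_3\pm z_2}u
\]
are $S''$-units. Theorem~\ref{main} gives
$h(\xi_\pm)\le D_K^{12}\,\Pi(S)^{24}\,e^{O(\Psi)}$. Finally,
\[
u^2=\frac{\alpha_2-\alpha_1}{\xi_+\xi_-},\qquad
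x=\alpha_1+\frac{(u^2+\alpha_3-\alpha_1)^2}{4u^2},
\]
so $h(x)\le2h(\xi_+)+2h(\xi_-)+O(1)$. This proves the first bound of the
corollary. The second follows from Lemma~\ref{Pi}. \qed

\end{document}
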